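\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\phi}{\varphi}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\sloppy
\title[Invariant subspaces with discrete spectrum]
{Differentiation-invariant subspaces of $C^\infty$\\ with discrete spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

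\begin{abstract}
We describe all closed differentiation-invariant subspaces of $C^\infty(a,b)$ with discrete spectrum, without any assumption on the density of the spectrum. Each of them is the limit of the sums of its residual part, its exponential monomials and the spaces $\{p(t)e^{nt}:\deg p<m_n\}$, for suitable $m_n=o(n)$. The subspaces with a given spectrum and a given residual interval form either a single point or a continuous chain isomorphic to $[0,1]$ or to $[0,1)$. We also give necessary and sufficient conditions for spectral synthesis in an individual subspace. Finally, we show that if the spectrum is not discrete, then differentiation on quotients of invariant subspaces can model any operator on a nuclear Fr\'echet space.
\end{abstract}

\maketitle

\section{Introduction}

Let $C^\infty(a,b)$ carry its standard Fr\'echet topology and let $D=\frac{d}{dt}$. A subspace $L$ is called \emph{$D$-invariant} if it is closed and $DL\subset L$. Two kinds of examples are at hand. For a relatively closed set $S\subset(a,b)$ there is the space
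$$
L_S=\{f\in C^\infty(a,b):\ f^{(j)}|_S=0,\ j\ge0\}.
$$
For a discrete set $\Lambda\subset\CC$ with multiplicities there is the closure of $\cE(\Lambda)$, the linear span of the functions $t^je^{i\lambda t}$ with $\lambda\in\Lambda$ and $j$ less than the multiplicity of $\lambda$.

Aleman and Korenblum \cite{AK} showed that a proper $D$-invariant subspace $L$ falls into one of three classes:

(i) $\sigma(D|_L)=\CC$;

(ii) $\sigma(D|_L)=\emptyset$, in which case $L=L_I$ for an interval $I$;

(iii) $\sigma(D|_L)$ is a nonempty discrete set of eigenvalues.

\noindent In cases (ii) and (iii) we say that the spectrum is \emph{discrete} and write it as $i\Lambda$. The multiplicities are chosen so that $\cE(\Lambda)$ is the span of all exponential monomials in $L$. The smallest relatively closed interval $I$ with $L_I\subset L$ is the \emph{residual interval} of $L$. We denote by $\cL(\Lambda,I)$ the family of all $D$-invariant subspaces with these data. The spectral synthesis problem of \cite{AK} asks whether every $L\in\cL(\Lambda,I)$ satisfies
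\begin{equation}\label{synth}
L=\overline{L_I+\cE(\Lambda)}.
\end{equation}

Let $R(\Lambda)$ be the supremum of the lengths of the intervals on which $\cE(\Lambda)$ is dense in $L^2$ (zero if there are none). If $\cL(\Lambda,I)$ is nonempty, then $R(\Lambda)\le|I|$. Aleman, Baranov and Belov \cite[Theorems 1.1--1.3 and Section 5]{ABB} proved that \eqref{synth} holds if $I$ is not compact or if $R(\Lambda)<|I|$. They also showed that it may fail in the remaining \emph{critical case}, when $I$ is compact and $R(\Lambda)=|I|$. Abuzyarova \cite{Ab} obtained the positive results by another method. Later Baranov and Belov \cite{BB} proved that $\cL(\Lambda,I)$ is totally ordered by inclusion. They also characterized, in terms of weighted polynomial approximation, the critical spectra for which it has only one element. This leaves the following question.

\smallskip
\emph{What are the members of $\cL(\Lambda,I)$ when synthesis fails, and how many are there?}
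\smallskip

Our first theorem removes the density hypothesis from the main theorem of \cite{ABB}. What may be missing from \eqref{synth} is a thin family of exponential monomials whose exponents escape to infinity. For a sequence $m=(m_n)_{n\ge1}$ of nonnegative integers, let $\cS(\Lambda,I,m)$ be the set of all limits in $C^\infty(a,b)$ of sequences
\begin{equation}\label{approx}
f_n=g_n+e_n+p_n(t)e^{nt},\qquad g_n\in L_I,\quad e_n\in\cE(\Lambda),
\end{equation}
where $p_n$ is a polynomial of degree less than $m_n$. For $m_n\equiv0$ this is the right-hand side of \eqref{synth}.

\begin{theorem}\label{main1}
Every $L\in\cL(\Lambda,I)$ has the form
$$
L=\cS(\Lambda,I,m),\qquad m_n=o(n).
$$
Conversely, in the critical case every set $\cS(\Lambda,I,m)$ either belongs to $\cL(\Lambda,I)$ or equals $C^\infty(a,b)$.
\end{theorem}

The next theorem determines the order type of $\cL(\Lambda,I)$. It shows that as soon as synthesis fails there is a continuum of subspaces, and that their chain has no gaps. For a compactly supported distribution $\phi$ we put $\hat\phi(z)=\phi(e^{izt})$.

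\begin{theorem}\label{main2}
Suppose that we are in the critical case and that $\cL(\Lambda,I)$ is nonempty. Then either it has one element, or $\cL(\Lambda,I)=\{L(s)\}_{s\in\Delta}$, where $\Delta$ is $[0,1]$ or $[0,1)$, the map $s\mapsto L(s)$ is strictly increasing, $L(0)=\overline{L_I+\cE(\Lambda)}$, and
$$
L(s)=\bigcap_{s'>s}L(s')\quad(s<1),\qquad L(s)=\overline{\bigcup_{s'<s}L(s')}\quad(s>0).
$$
More precisely:

{\rm(a)} If there is a distribution $\gamma$ supported on $I$ such that the zero set of $\hat\gamma$ is exactly $\Lambda$, counting multiplicities, then $\{f:\gamma(f^{(j)})=0,\ j\ge0\}$ is the largest member of $\cL(\Lambda,I)$. Either it is the only member, or $\Delta=[0,1]$.

{\rm(b)} If there is no such $\gamma$, then $\Delta=[0,1)$ and $\bigcup_sL(s)$ is dense in $C^\infty(a,b)$.
\end{theorem}

The two possibilities in (a) are distinguished by the criterion of \cite{BB}. Both types of $\Delta$ occur. For instance, if $I=[-\pi,\pi]$ and $\Lambda=\{1,2,\dots\}$, then $\cL(\Lambda,I)$ consists precisely of the spaces
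\begin{equation}\label{explicit}
\Big\{f:\ \int_{-\pi}^{\pi}f(t)\,e^{is\tan(t/2)}e^{int}\,dt=0,\ \ n=0,1,2,\dots\Big\},\qquad 0\le s<\infty.
\end{equation}

The position of $L$ in its chain can be read off from the function
$$
\delta(y,L)=\dist_{L^2(I)}(e^{yt},L),\qquad y\in\RR.
$$

\begin{theorem}\label{main3}
Let $I$ be compact and $L\in\cL(\Lambda,I)$. The following are equivalent.

{\rm(1)} $L$ satisfies \eqref{synth}.

{\rm(2)} For some $N$ and all large $|y|$ we have $\delta(y,\cE(\Lambda))\le|y|^N\delta(y,L)$.

{\rm(3)} If $\Psi$ is an entire function of zero exponential type and $\Psi\hat\phi$ has at most polynomial growth on $\RR$ for each $\phi\in L^\perp$, then $\Psi$ is a polynomial.

Moreover, if $L$ is not dense in $L^2(I)$, then $L^\perp$ consists precisely of the distributions $\phi$ supported on $I$ which annihilate $\cE(\Lambda)$ and satisfy $|\phi(e^{yt})|\le|y|^N\delta(y,L)$ for some $N$ and all large $|y|$.
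\end{theorem}

Condition (3) is a close relative of Abuzyarova's criterion \cite[Theorem 1]{Ab}. The latter says that \eqref{synth} holds if and only if $L^\perp$ contains some $\phi\ne0$ together with all distributions whose transforms are multiples of $\hat\phi$ by functions of zero type.

One would like to drop the remaining hypothesis, that the spectrum is discrete. The structure of the subspaces of class (i) is not understood (see \cite{AlB}), and we do not classify them. Instead we show that such a classification would include the invariant subspace lattices of all operators on all nuclear Fr\'echet spaces.

\begin{theorem}\label{main4}
There is a countable, relatively closed set $S\subset(a,b)$ with the following property. For every continuous linear operator $T$ on a complex nuclear Fr\'echet space there is a $D$-invariant subspace $L\supset L_S$ with $\sigma(D|_L)=\CC$ such that the operator induced by $D$ on $L/L_S$ is similar to $T$.
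\end{theorem}

Atzmon \cite{At} constructed an operator without nontrivial invariant subspaces on an infinite-dimensional nuclear Fr\'echet space. Hence, in contrast with Theorem \ref{main2}, class (i) contains pairs $L_S\subset L$ with $\dim L/L_S=\infty$ and no $D$-invariant subspace in between.

As in \cite{ABB,BB}, we pass to Hilbert spaces of entire functions that are closed under division. The main step is Proposition \ref{key}, by which every such space of infinite dimension generates a \emph{closed} module over the polynomials. Its counterpart in de Branges' theory is the absence of two adjacent indivisible intervals. This was found in \cite{BB} at the end of the chain associated with $\Lambda$, and in \cite{BeBo} for spectral measures on $\Z$. Our proof uses the Cauchy transform device from de Branges' ordering theorem \cite{dB}. Membership criteria by majorization go back to Krasichkov-Ternovskii (see \cite{Ab}) and appear for de Branges spaces in \cite{BW}. The passage to the limit follows the scheme of Aronszajn and Smith \cite{AS}. Theorem \ref{main1} is a form of Nikolski's approximate spectral synthesis; see \cite{Sh,AM} for results of this kind in other settings.

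\smallskip
\textbf{Organization of the paper.} Sections \ref{s2} and \ref{s3} contain the proof of Theorem \ref{main1}. Theorem \ref{main2} and the examples are treated in Section \ref{s4}, Theorem \ref{main3} in Section \ref{s5}, and Theorem \ref{main4} in Section \ref{s6}.

\section{Proof of Theorem \ref{main1}}\label{s2}

\subsection{Preliminaries}
If $I$ is not compact, we take $m_n\equiv0$ by \cite{ABB}. So let $I=[\alpha,\beta]$. We identify a distribution with its Fourier transform $F$, and write $I(F)$ for the convex hull of its support. Let $\cP_I$ be the set of all $F$ with $I(F)\subset I$, together with $0$. By the Paley--Wiener--Schwartz theorem, $\cP_I$ is the increasing union of the Hilbert spaces
$$
\cH_k=\Big\{F\in\cP_I:\ \|F\|_k^2=\int_\RR\frac{|F(x)|^2\,dx}{(1+x^2)^k}<\infty\Big\},\qquad k\in\Z.
$$
We use the following standard facts.

\smallskip
(A) A subset of $\cP_I$ is equicontinuous on $C^\infty(a,b)$ if and only if it is bounded in some $\cH_k$. Bounded sets in $\cH_k$ are normal families. For a bounded sequence in $\cH_k$, the following are equivalent: locally uniform convergence, weak convergence in $\cH_k$, norm convergence in $\cH_{k+1}$, and weak-star convergence of the distributions.

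(B) A subspace $X\subset\cP_I$ is weak-star closed if and only if $X\cap\cH_k$ is closed in $\cH_k$ for all large $k$. This is the Krein--\v Smulian theorem combined with (A).

(C) If $F(w)=0$, then $\|F/(z-w)\|_{k-1}\le C\|F\|_k$, uniformly for $w$ in a compact set.

(D) If $F\in\cH_k$, then $\|F/(z-w)\|_k\to0$ as $w\to\infty$ along the zeros of $F$.
\smallskip

To see (D), use dominated convergence on the set $|x-w|\ge1$. On its complement, use the maximum principle in the disc $|z-w|\le2$ and the fact that $F(z)=o(|z|^k)$ in every horizontal strip.

Let $\cA$ be the set of $F\in\cP_I$ which vanish on $\Lambda$, counting multiplicities. It is the annihilator of $L_I+\cE(\Lambda)$. We call $w$ a \emph{free zero} of $F\in\cA$ if $F/(z-w)\in\cA$. A nonzero $F\in\cA$ is \emph{rich} if it has infinitely many free zeros. A linear subspace $X\subset\cA$ is
\begin{itemize}
\item \emph{divisible} if $F/(z-w)\in X$ whenever $F\in X$ and $w$ is a free zero of $F$;
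\item \emph{full} if $I$ is the closed convex hull of the intervals $I(F)$, $F\in X\setminus\{0\}$;
\item a \emph{module} if it is divisible, full, weak-star closed, and $zX\subset X$;
\item \emph{admissible in $\cH_k$} if it is divisible, full, and a closed subspace of $\cH_k$.
\end{itemize}
A proper $D$-invariant subspace has discrete spectrum if and only if its annihilator is divisible with respect to its own set of common zeros; see \cite[Proposition 3.1]{AK} and \cite[Section 2]{Ab}. Hence $L\mapsto L^\perp$ is an order-reversing bijection of $\cL(\Lambda,I)$ onto the set of modules, and \eqref{synth} means that $L^\perp=\cA$. We write $\CC[z]X$ for the linear span of the products of polynomials and elements of $X$.

\begin{lemma}\label{div}
Let $X\ne\{0\}$ be divisible.

{\rm(1)} If $X$ contains a rich function, then $X$ is spanned by its rich functions, and $\dim(X\cap\cH_k)=\infty$ for all $k$. Otherwise $X$ contains a function $G$ without free zeros, and $X\subset\CC[z]G$ for every such $G$.

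{\rm(2)} The closure of $X\cap\cH_k$ in $\cH_k$ is divisible.

{\rm(3)} Let $zX\subset X$ and $X\cap\cH_k\neq\{0\}$. Choose $u\notin\RR$ and $F_0\in X\cap\cH_k$ with $F_0(u)=1$. Then
\begin{equation}\label{decomp}
X\cap\cH_{l+1}=\CC F_0+(z-u)(X\cap\cH_l),\qquad l\ge k.
\end{equation}
In particular $X=\CC[z](X\cap\cH_k)$, and $X$ is weak-star closed if $X\cap\cH_k$ is closed in $\cH_k$.
\end{lemma}

\begin{proof}
(1) Let $F\in X$ be rich, and let $H\in X\setminus\{0\}$ not be rich. Then $F/H$ has infinitely many zeros and finitely many poles. By Picard's theorem $F-cH$ is rich for some $c\ne0$, so $H$ is a combination of two rich functions. Dividing $F$ by more and more of its free zeros gives infinitely many independent elements of $X\cap\cH_k$.

If $X$ has no rich function, we obtain $G$ by dividing out all free zeros of any nonzero element. For $F\in X$ the entire function $F/G$ is either constant or takes each value finitely often. Hence it is a polynomial.

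(2) Let $F_n\to F\ne0$ in $\cH_k$, $F_n\in X$, and let $w$ be a free zero of $F$. By Hurwitz's theorem, $F_n$ has a free zero $w_n$ for large $n$, with $w_n\to w$. By (A) and (C), $F_n/(z-w_n)\to F/(z-w)$ in $\cH_k$.

(3) To get \eqref{decomp}, divide $F-F(u)F_0$ by $z-u$. Multiplication by $z-u$ is an isomorphic embedding of $\cH_l$ into $\cH_{l+1}$. So the last claim follows by induction and (B).
\end{proof}

\subsection{Admissible subspaces}
For a closed subspace $M\subset\cH_k$ put
$$
\rho_M(w)=\sup\{|F(w)|:\ F\in M,\ \|F\|_k\le1\}.
$$
The proofs of the next two propositions are postponed to Section \ref{s3}.

\begin{proposition}\label{key}
Let $M$ be admissible in $\cH_k$.

{\rm(a)} $\CC[z]M$ is the set of all $H\in\cA$ such that $|H(iy)|\le|y|^N\rho_M(iy)$ for some $N$ and all real $y$ of large modulus.

{\rm(b)} If $\dim M=\infty$, then $\CC[z]M$ is a module and $\CC[z]M\cap\cH_{k-1}\subset M$.
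\end{proposition}

\begin{proposition}\label{order}
Of any two admissible subspaces of $\cH_k$, one contains the other.
\end{proposition}

Proposition \ref{order} is a version of de Branges' ordering theorem and is essentially contained in \cite{BB}.

If $R(\Lambda)<|I|$, we again take $m_n\equiv0$ by \cite{ABB} (see also Remark \ref{old}). For the rest of this section we assume that $R(\Lambda)=|I|$. We also assume that $\cA\ne\{0\}$, since otherwise $\cL(\Lambda,I)$ is empty and $\cS(\Lambda,I,m)=C^\infty(a,b)$.

Convolution with a test function of small support shows that $R(\Lambda)\le|I(F)|$ for every nonzero $F\in\cA$. Hence
\begin{equation}\label{crit}
I(F)=I,\qquad F\in\cA\setminus\{0\},
\end{equation}
and all nonzero subspaces of $\cA$ are full.

If $G\in\cA$ has no free zeros, then $\CC G$ is admissible in $\cH_k$ for large $k$. By Proposition \ref{order}, such a $G$ is unique up to a constant factor. \emph{We fix $k\ge0$ such that $G\in\cH_k$ if $G$ exists, and write $\cH=\cH_k$.}

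By Lemma \ref{div}, every nonzero divisible subspace has a nonzero element in $\cH$, and every module $J$ equals $\CC[z](J\cap\cH)$. By Proposition \ref{order} the modules are totally ordered, and $G$, if it exists, belongs to all of them.

\begin{lemma}\label{closure}
The weak-star closed span of any nonempty family of nonzero divisible subspaces $X_\nu$ with $zX_\nu\subset X_\nu$ is a module.
\end{lemma}

\begin{proof}
The closures of the spaces $X_\nu\cap\cH$ in $\cH$ are admissible, so they form a chain. The closure $M$ of their union is again admissible. By Lemma \ref{div}(3), the span in question is the weak-star closure of $\CC[z]M$. If $\dim M=\infty$, we apply Proposition \ref{key}(b). If $\dim M<\infty$, then every $X_\nu$ equals $\CC[z]G$ by Lemma \ref{div}(1). This space is then closed by Lemma \ref{div}(3).
\end{proof}

In particular, if $G$ exists, the weak-star closure $J_G$ of $\CC[z]G$ is the smallest module.

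\subsection{Passing to the limit}
Let $\cA_{n,q}$ be the set of $F\in\cA$ which vanish at $-in$ to order at least $q$. Fix a sequence $m$. The functions \eqref{approx} form a linear space $Y_n$ whose annihilator is $\cA_{n,m_n}$. With each infinite set $\cN\subset\N$ we associate two spaces:
\begin{itemize}
\item $X_\cN$ is the set of locally uniform limits, along $\cN$, of sequences $F_n\in\cA_{n,m_n}$ that are bounded in some $\cH_l$;
\item $M_\cN$ is the set of $F\in\cH$ such that $\dist_\cH(F,\cA_{n,m_n+1}\cap\cH)\to0$ along $\cN$.
\end{itemize}
Clearly $M_\cN\subset X_\cN\subset\cA$, the space $M_\cN$ is closed in $\cH$, and $zX_\cN\subset X_\cN$. Both spaces are divisible. This is proved as in Lemma \ref{div}(2), since the zeros $w_n$ used there differ from $-in$ for large $n$.

\begin{lemma}\label{limit}
{\rm(1)} A function belongs to $\cS(\Lambda,I,m)$ if and only if it is annihilated by all the spaces $X_\cN$.

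{\rm(2)} If $X_\cN$ contains a rich function, then $\dim M_\cN=\infty$ and $X_\cN=\CC[z]M_\cN$.
\end{lemma}

\begin{proof}
(1) Let $f_n\to f$ with $f_n\in Y_n$, and let $\phi\in X_\cN$ be the limit of an equicontinuous sequence $\phi_n\in Y_n^\perp$. Then $\phi(f)=\lim\phi_n(f_n)=0$.

Conversely, let $f\notin\cS(\Lambda,I,m)$. The space is metrizable, so there are a continuous seminorm $p$ and $\vep>0$ such that $\inf_{g\in Y_n}p(f-g)\ge\vep$ for infinitely many $n$. For these $n$ the Hahn--Banach theorem gives $\phi_n\in Y_n^\perp$ with $|\phi_n|\le p$ and $|\phi_n(f)|\ge\vep$. By (A), a subsequence converges to an element $\phi$ of some $X_\cN$, and $\phi(f)\ne0$.

(2) Let $F=\lim F_n\in X_\cN$ be rich, with $(F_n)$ bounded in $\cH_l$, $l\ge k$. Take a monic polynomial $P$ whose zeros are $l-k+2$ distinct free zeros of $F$. By Hurwitz's theorem there are monic polynomials $P_n\to P$ of the same degree with $F_n/P_n\in\cA_{n,m_n}$ for large $n\in\cN$. By (C) these quotients are bounded in $\cH_{k-2}$, so they converge to $F/P$ in $\cH_{k-1}$. Therefore
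$$
\Big(1+\frac z{in}\Big)\frac{F_n}{P_n}\in\cA_{n,m_n+1}\qquad\text{and}\qquad\Big(1+\frac z{in}\Big)\frac{F_n}{P_n}\to\frac FP\quad\text{in }\cH.
$$
Thus the rich function $F/P$ lies in $M_\cN$. Both claims now follow from Lemma \ref{div}(1).
\end{proof}

By Lemmas \ref{closure} and \ref{limit}(1), $\cS(\Lambda,I,m)$ is closed, and its annihilator is either $\{0\}$ or a module. This proves the converse part of Theorem \ref{main1}.

\subsection{Choice of the multiplicities}
Fix an orthonormal basis $(v_j)$ of $\cH$. For a subspace $X\subset\cA$, let $\Pi_X$ be the orthogonal projection of $\cH$ onto the closure of $X\cap\cH$, and put
$$
\tau(X)=\sum_j2^{-j}\|\Pi_Xv_j\|_k^2.
$$
The function $\tau$ is strictly increasing on closed subspaces of $\cH$, and therefore on modules.

\begin{proposition}\label{level}
For $0<r\le\tau(\cA)$ there is a smallest module $J(r)$ with $\tau(J(r))\ge r$. It is the annihilator of $\cS(\Lambda,I,m)$ for some $m$ with $m_n=o(n)$. Moreover, either $G$ exists and $J(r)=J_G$, or $J(r)=\CC[z]M$ for an admissible $M\subset\cH$ with $\dim M=\infty$ and $\tau(M)\le r$.
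\end{proposition}

\begin{proof}
For fixed $n$ the spaces $\cA_{n,q}$ decrease from $\cA$ to $\{0\}$, so $\tau(\cA_{n,q})\to0$ as $q\to\infty$. Define $m_n$ by
$$
\tau(\cA_{n,m_n+1})<r\le\tau(\cA_{n,m_n}).
$$
Let $\Pi_n'$ and $\Pi_n$ be the projections that correspond to these two spaces. Let $J$ be the weak-star closed span of all $X_\cN$, that is, the annihilator of $\cS(\Lambda,I,m)$.

For $F\in M_\cN$ we have $\Pi_n'F\to F$ along $\cN$, whence
$$
|\langle v_j,F\rangle_k|\le\|F\|_k\liminf_{n\in\cN}\|\Pi_n'v_j\|_k.
$$
So $\|\Pi_{M_\cN}v_j\|_k\le\liminf_{n\in\cN}\|\Pi_n'v_j\|_k$, and Fatou's lemma gives $\tau(M_\cN)\le r$. Now let $J'$ be any module with $\tau(J')\ge r$. By Proposition \ref{order} and the strict monotonicity of $\tau$, we have $M_\cN\subset J'$. If $X_\cN$ contains a rich function, then $X_\cN\subset J'$ by Lemma \ref{limit}(2). Otherwise $X_\cN$ is $\{0\}$ or $\CC[z]G$, and again $X_\cN\subset J'$. Hence $J\subset J'$.

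Every infinite subset of $\N$ contains an infinite set $\cN$ along which $\Pi_n$ converges in the weak operator topology to some $Q$, $0\le Q\le1$. The range of $Q$ lies in $X_\cN\cap\cH$, so $Q\le\Pi_{X_\cN}$ and
$$
\tau(X_\cN)\ge\sum_j2^{-j}\langle Qv_j,v_j\rangle_k=\lim_{n\in\cN}\tau(\cA_{n,m_n})\ge r.
$$
By Lemma \ref{closure}, the closure of $X_\cN$ is a module on which $\tau\ge r$. It contains $J$ by the previous paragraph, so it equals $J$. Thus $J=J(r)$ exists. If $X_\cN$ has no rich function, then $J=J_G$. Otherwise $X_\cN=\CC[z]M_\cN$ is already closed by Proposition \ref{key}(b), and we take $M=M_\cN$.

It remains to show that $m_n=o(n)$. If not, we can choose $\cN$ as above with $m_n\ge\vep n$ for $n\in\cN$. Pick $j$ with $F=Qv_j\ne0$ and put $F_n=\Pi_nv_j$. The function $e^{-i\beta z}(z-i)^{-k}F_n(z)$ lies in the unit ball of the Hardy space $H^2$ of the lower half-plane, and it has a zero of order at least $m_n$ at $-in$. Dividing by the corresponding Blaschke product, we get for $1\le y\le n$
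$$
|F_n(-iy)|\le Cy^ke^{\beta y}\Big(\frac{n-y}{n+y}\Big)^{m_n}\le Cy^ke^{(\beta-2\vep)y}.
$$
In the limit the same bound holds for $F$ and all $y\ge1$. This contradicts \eqref{crit}.
\end{proof}

If $L\in\cL(\Lambda,I)$ and $r=\tau(L^\perp)$, then $J(r)=L^\perp$. Hence $L=\cS(\Lambda,I,m)$ with $m_n=o(n)$, and Theorem \ref{main1} is proved. \qed

\section{Proof of Propositions \ref{key} and \ref{order}}\label{s3}

In this section $I$ is compact, $k\in\Z$ is arbitrary, and nothing is assumed about $R(\Lambda)$.

\subsection{An entire function of zero type}
Let $M$ be admissible in $\cH_k$, let $H\in\cA\cap\cH_k$, and let $h\in\cH_k$ be orthogonal to $M$. Given $w\in\CC$, choose $F\in M$ for which $w$ is not a free zero. Then $H/F$ is analytic at $w$, and we put
$$
\Psi(w)=\Big\langle\frac{H-(H/F)(w)F}{z-w},\,h\Big\rangle_k.
$$
For two choices of $F$ the numerators differ by an element of $M$ with a free zero at $w$. So $\Psi(w)$ does not depend on $F$. The same $F$ serves in a neighbourhood of $w$, and hence $\Psi$ is entire. For every nonzero $F\in M$ we have, off the real line,
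\begin{equation}\label{psi}
\Psi=K_H-\frac HF\,K_F,\qquad\text{where}\quad K_F(w)=\int_\RR\frac{F(x)\overline{h(x)}}{x-w}\,\frac{dx}{(1+x^2)^k}.
\end{equation}
These Cauchy transforms satisfy
\begin{equation}\label{cauchy}
|K_F(w)|\le\frac{\|F\|_k\|h\|_k}{|\Im w|},\qquad\lim_{|y|\to\infty}(-iy)K_F(iy)=\langle F,h\rangle_k,
\end{equation}
and the same holds for $K_H$.

\begin{lemma}\label{zero}
The function $\Psi$ has zero exponential type. If $H$ is rich and $\Psi$ is a polynomial, then $H/(z-w)\perp h$ for every free zero $w$ of $H$.
\end{lemma}

\begin{proof}
All functions in \eqref{psi} are of bounded type in both half-planes, and Cauchy transforms of finite measures have nonpositive mean type. If $I(F)=[c,d]$, then the mean types of $F$ in the upper and lower half-planes are $-c$ and $d$. Since $M$ is full, in either half-plane we can choose $F$ so that the mean type of $H/F$ is less than any given positive number. Thus $\Psi$ has nonpositive mean type in both half-planes. By Krein's theorem \cite[Lecture 16]{Le} it has zero exponential type.

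At a free zero $w$ of $H$ we have $\Psi(w)=\langle H/(z-w),h\rangle_k$. By (D) these values tend to $0$ as $w\to\infty$. So if $\Psi$ is a polynomial, it vanishes identically.
\end{proof}

We also use a consequence of the Phragm\'en--Lindel\"of principle: an entire function of zero exponential type with at most polynomial growth on the imaginary axis is a polynomial.

\subsection{Proof of Proposition \ref{key}}
Let $J$ be the set described in (a). It is a divisible subspace with $zJ\subset J$, and it contains $\CC[z]M$.

Let $H\in J\cap\cH_k$ be rich, and let $h\perp M$. For $iy\notin\Lambda$, apply \eqref{psi} with a unit vector $F\in M$ such that $|F(iy)|=\rho_M(iy)$. This gives
$$
|\Psi(iy)|\le\frac{\|h\|_k}{|y|}\Big(\|H\|_k+\frac{|H(iy)|}{\rho_M(iy)}\Big)=O(|y|^N),\qquad|y|\to\infty.
$$
So $\Psi$ is a polynomial. Since $h$ is arbitrary, Lemma \ref{zero} shows that
\begin{equation}\label{quot}
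H/(z-w)\in M\quad\text{for every free zero $w$ of $H$}.
\end{equation}

Suppose that $\dim M<\infty$. The quotients in \eqref{quot} are linearly independent, so $J\cap\cH_k$ contains no rich function, and neither does $J$. By Lemma \ref{div}(1), $J\subset\CC[z]G$ for some $G\in M$. This proves (a) in this case.

Suppose that $\dim M=\infty$. A Hilbert space cannot have countably infinite algebraic dimension, so $M$ contains a rich function by Lemma \ref{div}(1). Then $J\cap\cH_{k-1}$ contains one as well, and is therefore spanned by its rich functions. If $H_0$ is one of them, then \eqref{quot} with $H=zH_0$ and $w=0$ gives $H_0\in M$. Hence
$$
J\cap\cH_{k-1}=M\cap\cH_{k-1},
$$
and this space is closed in $\cH_{k-1}$. By Lemma \ref{div}(3), $J$ is weak-star closed and $J=\CC[z](J\cap\cH_{k-1})\subset\CC[z]M$. This proves (a) and (b). \qed

\subsection{Proof of Proposition \ref{order}}
We use the following lemma of de Branges \cite[Section 35, Lemma 8]{dB}. If $\Psi_1,\Psi_2$ are entire functions of zero exponential type and $\min(|\Psi_1(w)|,|\Psi_2(w)|)\le C/|\Im w|$ for all nonreal $w$, then one of them vanishes identically.

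Suppose that neither of the admissible spaces $M_1,M_2$ contains the other. Choose $H_1\in M_1$ and $h_1\perp M_2$ with $\langle H_1,h_1\rangle_k\ne0$, and let $\Psi_1$ be the function associated with $M_2,H_1,h_1$. Define $H_2,h_2,\Psi_2$ symmetrically.

Write \eqref{psi} for $\Psi_1$ with $F=H_2$, and for $\Psi_2$ with $F=H_1$. At each point one of the ratios $H_1/H_2$, $H_2/H_1$ has modulus at most $1$. So de Branges' lemma applies, and we may assume that $\Psi_1\equiv0$. Then $H_2/H_1=K_{H_2}/K_{H_1}$, where the transforms are formed with $h_1$. As $\langle H_2,h_1\rangle_k=0$, \eqref{cauchy} gives $(H_2/H_1)(iy)\to0$ as $|y|\to\infty$. Now \eqref{psi} shows that $\Psi_2(iy)\to0$, whence $\Psi_2\equiv0$. By symmetry $(H_1/H_2)(iy)\to0$, which is absurd. \qed

\section{Proof of Theorem \ref{main2}}\label{s4}

\subsection{Absence of gaps}
We return to the critical case and to the notation of Section \ref{s2}. Note that $G=\hat\gamma$ when $\gamma$ exists.

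\begin{lemma}\label{gap}
Let $J_2$ be a module. Let $J_1\subsetneq J_2$ be either a module or, if $G$ does not exist, the space $\{0\}$. Then there is a module $J$ with $J_1\subsetneq J\subsetneq J_2$.
\end{lemma}

\begin{proof}
By assumption $J_2$ is not $J_G$, so it contains a rich function. Let $M_2$ be the closure of $J_2\cap\cH_{k-1}$ in $\cH$. It is admissible, and $\CC[z]M_2=J_2$ by Lemma \ref{div}. Hence $M_2\not\subset J_1$, and Proposition \ref{order} gives $J_1\cap\cH\subsetneq M_2$. Choose $r$ with
$$
\tau(J_1)<r<\tau(M_2).
$$
Then $J_1\subsetneq J(r)\subset J_2$. Suppose that $J(r)=J_2$. By Proposition \ref{level}, $J_2=\CC[z]M$ for an admissible $M\subset\cH$ with $\dim M=\infty$ and $\tau(M)\le r$. Proposition \ref{key}(b) then gives $M_2\subset M$. This contradicts $\tau(M_2)>r$.
\end{proof}

The modules form a totally ordered set with largest element $\cA$. By Lemma \ref{closure} each nonempty subset has a supremum, and by Lemma \ref{gap} the order is dense. The function $\tau$ embeds this set in $\RR$, so it has a countable order-dense subset. By Cantor's characterization of the real line, the set is a point, or is isomorphic to $[0,1]$ or to $(0,1]$.

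If $G$ exists, there is a smallest module $J_G$. It is the annihilator of $\{f:\gamma(f^{(j)})=0,\ j\ge0\}$, and we obtain (a). If $G$ does not exist, Lemma \ref{gap} shows that there is no smallest module. An intersection of modules is a module or $\{0\}$, so the intersection of all of them is $\{0\}$. This is (b).

Finally, the supremum of a family of modules is the closure of its union, and the infimum, when it exists, is its intersection. Passing to annihilators gives the two continuity relations. \qed

\subsection{Two examples}
Let $I=[-\pi,\pi]\subset(a,b)$.

\smallskip
\emph{A chain of type $[0,1]$.} Let $\Lambda=\Z\setminus\{1,4,9,\dots\}$. This set has density $1$ and $\sin\pi z\in\cA$, so $R(\Lambda)=2\pi$. The function
$$
G(z)=\frac{\sqrt z\,\sin\pi z}{\sin\pi\sqrt z}
$$
has type $\pi$, is $O(1+|x|)$ on $\RR$, and has zero set $\Lambda$. Since $|G(n^2)|=2n^2$, the space $\CC[z]G\cap\cH_l$ has finite dimension for each $l$. Hence $J_G=\CC[z]G$ by (B). This module does not contain $\sin\pi z$, so $\Delta=[0,1]$.

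\smallskip
\emph{A chain of type $[0,1)$.} Let $\Lambda=\{1,2,\dots\}$. We verify \eqref{explicit}. For $u$ in the Hardy space $H^2$ of the disc put
$$
F_u(z)=\int_{-\pi}^\pi u(e^{it})e^{izt}\,dt.
$$
These functions form $\cA\cap\cH_0$. A nonzero $u$ cannot vanish on an arc, so $R(\Lambda)=2\pi$. By Lindel\"of's theorem no function of exponential type has zero set $\Lambda$. Thus $G$ does not exist, and we may take $k=0$. Let
$$
\theta_s(\zeta)=\exp\Big(-s\,\frac{1-\zeta}{1+\zeta}\Big),\qquad M_s=\{F_u:\ u\in\theta_sH^2\},\qquad s\ge0,
$$
so that $\theta_s(e^{it})=e^{is\tan(t/2)}$. Such subspaces appear, for the Volterra operator, in \cite{AK2}. Recall that $u\in H^2$ belongs to $\theta_sH^2$ if and only if
\begin{equation}\label{radial}
\limsup_{x\to1-}\,(1-x)\log|u(-x)|\le-2s.
\end{equation}

Each $M_s$ is divisible. Indeed, let $u\in\theta_sH^2$ and $F_u=(z-w)F_v$ with $v\in H^2$. Since $F_v\in\cH_{-1}$, the function $v$ is continuous in the closed disc and $v(-1)=0$. Evaluating at $z=0,-1,-2,\dots$ gives $u=-\zeta v'-wv$. Hence
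$$
v(-x)=x^{-w}\int_x^1\xi^{w-1}u(-\xi)\,d\xi,
$$
and $v$ inherits \eqref{radial} from $u$.

The spaces $M_s$ decrease continuously from $\cA\cap\cH_0$ to $\{0\}$. By Proposition \ref{order} they are all the admissible subspaces of $\cH_0$. So the modules are exactly the spaces $\CC[z]M_s$. These are distinct by Proposition \ref{key}(b), because for $s'<s$ the function $u=(1+\zeta)^2\theta_{s'}$ gives an element $F_u\in M_{s'}\cap\cH_{-1}$ outside $M_s$.

It remains to check that $M_s$ is weak-star dense in $\CC[z]M_s$. Let $F\in\CC[z]M_s\cap\cH_l$ be nonzero, hence rich. As $w\to\infty$ along its free zeros, the functions $wF/(w-z)\in\CC[z]M_s\cap\cH_{l-1}$ tend to $F$ in $\cH_{l+1}$, by (D) applied to $zF$. Induction on $l$, starting from $l=-1$, completes the proof.

\section{Proof of Theorem \ref{main3}}\label{s5}

Put $J=L^\perp$, $M=J\cap\cH_0$ and $M^0=\cA\cap\cH_0$. By duality in $L^2(I)$,
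$$
\delta(y,L)=\sqrt{2\pi}\,\rho_M(-iy),\qquad\delta(y,\cE(\Lambda))=\sqrt{2\pi}\,\rho_{M^0}(-iy).
$$
If $L$ is not dense in $L^2(I)$, then $M\ne\{0\}$. By Lemma \ref{div}(3), $J=\CC[z]M$, so $M$ is admissible. The last assertion of the theorem is now Proposition \ref{key}(a).

We note once and for all that $J=\cA$ if $\cA$ has no rich function. Indeed, in that case $\cA\subset\CC[z]G$ for some $G\in J$, by Lemma \ref{div}(1).

\smallskip
(1)$\Leftrightarrow$(2). Clearly (1) implies (2). Assume (2). If $M\ne\{0\}$, then $M^0\subset J$ by Proposition \ref{key}(a), and so $\cA=\CC[z]M^0\subset J$. If $M=\{0\}$, then (2) forces $M^0=\{0\}$, so $\cA$ has no rich function.

\smallskip
(1)$\Rightarrow$(3). If $\Psi$ is as in (3), then $\Psi\cA\subset\cA$ by the Paley--Wiener--Schwartz theorem. Fix $k$ with $\cA\cap\cH_k\ne\{0\}$, and let $\rho_l$ denote $\rho_{\cA\cap\cH_l}$. The closed convex sets $\{F\in\cA\cap\cH_k:\|\Psi F\|_l\le l\}$, $l\in\N$, cover $\cA\cap\cH_k$. By Baire's theorem, multiplication by $\Psi$ maps this space boundedly into some $\cH_l$, $l\ge k$. Hence $|\Psi|\rho_k\le C\rho_l$.

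On the other hand, \eqref{decomp} gives $\rho_{j+1}(w)\le C_j(1+|w|)\rho_j(w)$ for $j\ge k$. Since $\rho_k>0$ off $\Lambda$, we get $|\Psi(w)|\le C(1+|w|)^{l-k}$. So $\Psi$ is a polynomial.

\smallskip
(3)$\Rightarrow$(1). Suppose that $J\ne\cA$. Then $\cA$ is spanned by its rich functions, so there is a rich $H\in\cA\setminus J$. Take $k$ with $H\in\cH_k$ and $M'=J\cap\cH_k\ne\{0\}$. For a free zero $w$ of $H$ we have $H/(z-w)\notin M'$. Choose $h\perp M'$ which is not orthogonal to $H/(z-w)$. By Lemma \ref{zero}, the function $\Psi$ associated with $M',H,h$ has zero type and is not a polynomial.

For $F\in M'$ we have $F\Psi=FK_H-HK_F$ by \eqref{psi}. By \eqref{cauchy}, this function has at most polynomial growth on the line $\RR+i$. It is of exponential type, so the same is true on $\RR$. Since $J=\CC[z]M'$, condition (3) fails. \qed

\begin{remark}\label{old}
Theorem \ref{main3} contains the main theorem of \cite{ABB}; the deduction is parallel to \cite[Lemma 1 and Theorem 2]{Ab}. If $R(\Lambda)<|I|$, there is a compact interval $I'$ in the interior of $I$ such that $\cA'=\cA\cap\cP_{I'}\ne\{0\}$. Let $H\in\cA'$, let $k$ be large, and let $h\in\cH_k$ be orthogonal to $J\cap\cH_k$. In each half-plane we can choose $F$ in \eqref{psi} so that $H/F$ has negative mean type. Then $\Psi-K_H$ decays exponentially along the imaginary axis. Hence $\Psi\equiv0$, and $\langle H,h\rangle_k=0$ by \eqref{cauchy}. Thus $\cA'\subset J$. The argument for (1)$\Rightarrow$(3), applied to $\cA'$, now shows that $L$ satisfies (3).
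\end{remark}

\section{Subspaces whose spectrum is the whole plane}\label{s6}

In this section we prove Theorem \ref{main4}. The idea is to realize a backward shift, which is universal as in Rota's model \cite{Ro}.

Choose points $c_j\in(a,b)$ increasing to $b$, and numbers $\eta_j>0$ with $c_j+\eta_j<c_{j+1}$. Put
$$
t_{j,q}=c_j+\frac{\eta_j}q,\qquad S_j=\{c_j\}\cup\{t_{j,q}:q\ge1\},\qquad S=\bigcup_jS_j,\qquad S'=\{c_j:j\ge1\}.
$$
Let $\mathbf s$ be the space of rapidly decreasing sequences. Let $W$ be the product of countably many copies of $\mathbf s^\N$, indexed by $n\ge0$, and let $B(w_0,w_1,\dots)=(w_1,w_2,\dots)$ be the backward shift on $W$.

\begin{lemma}\label{whitney}
The map $\Phi f=\big(f^{(n)}(t_{j,q})\big)_{n,j,q}$ is a continuous surjection of $L_{S'}$ onto $W$ with kernel $L_S$, and $\Phi D=B\Phi$.
\end{lemma}

\begin{proof}
By Taylor's formula at $c_j$, the sequence $q\mapsto f^{(n)}(t_{j,q})$ lies in $\mathbf s$ and depends continuously on $f\in L_{S'}$. Only surjectivity needs further proof.

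An element of $W$ prescribes a jet $(A_n(t))_{n\ge0}$ at each point $t=t_{j,q}$, and we prescribe the zero jet at $c_j$. For distinct $t,t'\in S_j$ we have $(t-c_j)^2\le2\eta_j|t-t'|$. By rapid decrease, both $A_n(t)$ and $A_n(t')$ are $O(|t-t'|^N)$ for all $n$ and $N$. So Whitney's compatibility conditions hold on the compact set $S_j$, and the jets extend to a smooth function. The sets $S_j$ are disjoint and form a locally finite family, so these extensions can be glued by cut-off functions.
\end{proof}

Let $T$ be a continuous operator on a nuclear Fr\'echet space $X$. By the K\=omura--K\=omura theorem \cite{KK} there is a topological embedding $\iota:X\to\mathbf s^\N$. The map $x\mapsto(\iota T^nx)_{n\ge0}$ is an isomorphism of $X$ onto a closed subspace $Y\subset W$, and it intertwines $T$ with $B$. The space $L=\Phi^{-1}(Y)$ is $D$-invariant. By Lemma \ref{whitney} and the open mapping theorem, the operator induced by $D$ on $L/L_S$ is similar to $B|_Y$, and hence to $T$.

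Finally, $L\subset L_{S'}$ contains no exponentials. If $\sigma(D|_L)\ne\CC$, then $L$ is of class (ii), so $L=L_K$ for an interval $K$. The inclusions $L_S\subset L_K\subset L_{S'}$ give $S'\subset K\subset S$. This is impossible, since $S'$ is infinite and $S$ is countable. \qed

\end{document}
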